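\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\kl}{\mathrm{Kl}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\EE}{\mathbb E}
\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Hyper-Kloosterman sums and multiplicative functions]{Orthogonality between hyper-Kloosterman sums and multiplicative functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11L05, 11N37, 11N25, 11T23}
\keywords{hyper-Kloosterman sum, multiplicative functions, equidistribution, bilinear forms}

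\begin{abstract}
Fix integers $n\geq2$ and $a,b\neq0$. We prove that the signs (for odd $n$, the arguments) of the hyper-Kloosterman sums $\kl_n(a,b;m)$ are equidistributed over the square-free $m$ with no prime factor above $\sqrt m$. On this set of positive density they are also orthogonal to every multiplicative function bounded by $1$. The main step is an estimate for bilinear forms in the modulus.

Combining it with spectral theory, we show that for almost all square-free $q\leq Y^\delta$ the sums $\kl_2(1,1;qp)$ cancel as $p$ runs over the primes up to $Y$. We also obtain a M\"obius randomness law, over all moduli, for suitably normalized Kloosterman sums.
\end{abstract}

\maketitle

\section{Introduction}

Fix integers $n\geq2$ and $a,b\neq0$, and consider the hyper-Kloosterman sum
\[
\kl_n(a,b;m)\coloneqq\sum_{\substack{x_1,\dots,x_n\bmod m\\x_1\cdots x_n\equiv1}}e\Big(\frac{a(x_1+\cdots+x_{n-1})+bx_n}{m}\Big).
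\]
If $m$ is square-free and $(x,m)=1$, put $K_m(x)\coloneqq m^{-(n-1)/2}\kl_n(a\overline x,b\overline x;m)$. Put $K_m(x)=0$ in all other cases, and write $K(m)\coloneqq K_m(1)$. Twisted multiplicativity then reads
\begin{equation}\label{eq:tm}
K_{qr}(x)=K_q(xr)K_r(xq).
\end{equation}

For $n=2$, Katz \cite{Katz80} asked whether $K(p)$ is positive for half of the primes, whether it has a limiting distribution, and whether it is the Hecke eigenvalue of a Maass form. These questions are open, and most work has concerned composite moduli. Fouvry and Michel \cite{FM07} showed that $\kl_2(1,1;m)$ takes each sign for $\gg X/\log X$ moduli $m\leq X$ with at most $23$ prime factors. After a series of improvements, $23$ has been replaced by $3$; see Matom\"aki--Xi \cite{MX26}, Hu--Liu--Zhang \cite{HLZ26} and the references there. These results rest on the Kuznetsov formula and are confined to $n=2$. By another method, Li and Zhong \cite{LZ26} constructed a weight, supported on $O(X/\log^2X)$ products of three primes, for which the two signs have asymptotically equal mass. For general twisted multiplicative sums, the bounds of \cite{FM03,KS21} are bounds for sums of absolute values.

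In the direction of the third question, Xi \cite{Xi20} showed that $K(m)$ differs from Hecke eigenvalues at many almost primes. Zhang \cite{Zhang25} proved, for every $n$, every constant $c\neq0$ and every multiplicative $f$, that $\kl_n(a,b;m)\neq cf(m)$ for almost all square-free $m$. His argument is algebraic and detects only exact equality. It leaves open whether $K(m)$ is \emph{correlated} with a multiplicative function, even with the constant function $1$. That is the question studied here.

Write $\sgn z=z/|z|$ for $z\in\mathbb C^\times$, and $\sgn0=0$. Let $P^+(m)$ be the largest prime factor of $m$. Throughout, $\nu$ is a fixed positive integer, assumed odd when $n$ is even.

\begin{theorem}\label{thm:sign}
As $X\to\infty$, uniformly over multiplicative functions $f$ with $|f|\leq1$,
\[
\sum_{\substack{m\leq X\\P^+(m)\leq\sqrt m}}f(m)\big(\sgn K(m)\big)^\nu=o(X).
\]
In particular, as $m$ runs over the square-free integers with $P^+(m)\leq\sqrt m$, the numbers $\sgn\kl_n(a,b;m)$ are equidistributed in $\{\pm1\}$ if $n$ is even, and on the unit circle if $n$ is odd.
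\end{theorem}

\begin{rmk}
These moduli form a proportion $1-\log2$ of the square-free integers. So for even $n$ each sign occurs for more than $15\%$ of all square-free moduli. Taking $f=\sgn\lambda_F$ for a cusp form $F$ with real Hecke eigenvalues, we see that on these moduli $K(m)\lambda_F(m)$ is positive as often as it is negative, up to $o(X)$.
\end{rmk}

The same method treats bilinear forms in the modulus.

\begin{theorem}\label{thm:bilinear}
Fix $\delta>0$. As $R\to\infty$, uniformly for $R^\delta\leq Q\leq R$ and $|\alpha_q|,|\beta_r|\leq1$,
\[
\sum_{q\leq Q}\ \sum_{\substack{r\leq R\\P^+(r)\leq\sqrt{QR}}}\alpha_q\beta_r\big(\sgn K(qr)\big)^\nu=o(QR).
\]
\end{theorem}

\begin{rmk}
For $Q=R$ the condition on $P^+(r)$ is empty. Thus no reciprocity law links the signs of $K_q(r)$ and $K_r(q)$, even approximately.

Our proofs of these two theorems use nothing about the factors $K_p$ at large primes except their periodicity. For such arguments the square root cannot be replaced by a larger power. Indeed, the integers $q<p$ are distinct modulo $p$, so the factor at $p$ could be redefined to make the value at $qp$ nonnegative for all $q<p$.
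\end{rmk}

For classical Kloosterman sums, spectral theory lets us reach moduli with a dominant prime factor. For square-free $q$ put
\[
\kappa(q)\coloneqq\frac1{\varphi(q)}\sum_{x\bmod q}|K_q(x)|=\prod_{p\mid q}\kappa(p).
\]
When $n=2$ and $q\leq Y^{1-\delta}$, the Weil and Brun--Titchmarsh inequalities give $\sum_{p\leq Y}|K(qp)|\ll\kappa(q)\pi(Y)$. We improve on this for almost all $q$.

\begin{theorem}\label{thm:primes}
Let $n=2$ and $a=b=1$, and fix $\delta>0$. As $Y\to\infty$, uniformly for $Y^\delta\leq Q\leq Y^{1-\delta}$,
\[
\sum_{q\leq Q}\frac{\mu^2(q)}{\kappa(q)}\max_{y\leq Y}\Big|\sum_{p\leq y}K(qp)\Big|=o\big(Q\pi(Y)\big).
\]
\end{theorem}

The quotient $K(m)/\kappa(m)$ is the Kloosterman sum divided by the mean absolute value of its Galois conjugates. It satisfies the M\"obius randomness law.

\begin{theorem}\label{thm:mobius}
Let $n=2$ and $a=b=1$. Then, summing over square-free $m$,
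\[
\sum_{m\leq X}\mu(m)\frac{K(m)}{\kappa(m)}=o(X).
\]
\end{theorem}

\begin{rmk}
Katz's questions concern the single multiplier $q=1$, which we do not reach. Nor do we prove $\sum\mu(m)K(m)=o(\sum|K(m)|)$. The sum of $|K(m)|$ is carried by integers with about $\frac8{3\pi}\log\log X$ prime factors, and the argument of Lemma~\ref{lm:rich} needs more than $\frac1{\log3}\log\log X$.
\end{rmk}

\subsection*{Outline of the proof}
A typical modulus $m\leq X$ with $P^+(m)\leq\sqrt m$ can be written as
\[
m=u\,h\,m_1m_2m_3,\qquad u=\ell gvw.
\]
Here each $m_i$ is at most about $\sqrt X$, the prime $h$ is a small power of $X$, and $v\asymp w$ are larger than $h^3$. The prime $\ell$ and the prime factors of $g$ are of size $X^{o(1)}$. The pair $v,w$ is found by the method of Maier and Tenenbaum \cite{MT84}.

By \eqref{eq:tm}, the factor modulo $m_1$ depends only on $u$ and on the pair $(m_1,hm_2m_3\bmod m_1)$. We view such pairs as the vertices of a $3$-uniform hypergraph with edges $(h,m_1,m_2,m_3)$. The factors modulo $m_i$ become arbitrary functions on the vertices, and the factor modulo $uh$ becomes a sign on each edge. Because $h$ varies, there are enough edges for random signs to cancel against all vertex functions. This is Lemma~\ref{lm:xor}, which adapts the refutation of semirandom XOR formulas \cite{AGK21,GKM22}, with the degree reweighting of Hsieh, Kothari and Mohanty \cite{HKM23}; see also \cite{GLY25}. Our randomness comes from $u$. By a tensor power trick, it suffices that products of boundedly many signs have mean smaller than a large negative power of $\log X$.

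That bound is Lemma~\ref{lm:bias}. We prove it with a second graph, in which the factors modulo $v$ and $w$ sit on the vertices. They disappear from the trace of a power of the adjacency matrix, and the factor modulo $\ell$ then gives cancellation by the work of Deligne and Katz. The closest earlier argument is that of Li and Zhong \cite{LZ26}, who treat the factors at two primes of equal size as arbitrary vertex values on a specially built graph. Our use of a high trace on a graph with small balls is in the spirit of Helfgott and Radziwi{\l}{\l} \cite{HR21}.

Section~\ref{sec:prelim} contains the preparatory lemmas. In \S\ref{sec:sign} we deduce Theorems~\ref{thm:sign} and~\ref{thm:bilinear} from Proposition~\ref{pr:main}, which is proved in \S\ref{sec:main}. Theorems~\ref{thm:primes} and~\ref{thm:mobius} are proved in \S\S\ref{sec:primes},~\ref{sec:mobius}.

\subsection*{Notation and Convention}
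The parameter $X$ is large in terms of all fixed quantities, and $\cL\coloneqq\log X$. Implied constants may depend on $n,a,b$.
\begin{itemize}
\item The letters $p,\ell,h$ denote primes, and $x\sim Y$ means $Y\leq x<2Y$.
\item A function is \emph{bounded} if its absolute value is at most $1$.
\item $z^\circ$ stands for $z$ or $\overline z$. The choice may vary between the factors of a product, but does not depend on the variables of summation.
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{Algebraic properties of hyper-Kloosterman sums}
We have $\kl_n(a\overline x,b\overline x;p)\equiv(-1)^{n-1}$ modulo $1-e(1/p)$, so $K_p(x)\neq0$ for $p\nmid x$. For even $n$ these sums are real. Deligne's bound is $|K_p(x)|\leq n$ for $p\nmid ab$.

Let $G=\mathrm{Sp}_n$ for even $n$ and $G=\mathrm{SL}_n$ for odd $n$. Let $\mu_n$ be the law of the trace on a maximal compact subgroup of $G(\mathbb C)$; it is symmetric for even $n$. A polynomial $P$ in $z,\overline z$ is \emph{centred} if $\int P\,d\mu_n=0$ and $|P|\leq1$ for $|z|\leq n$.

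\begin{lemma}\label{lm:products}
Let $P$ be centred and $\ell>2n|ab|$. Let $x_1,\dots,x_k\in\mathbb F_\ell^\times$ satisfy $x_1^{2n}\neq x_i^{2n}$ for all $i\geq2$. Then, with $C$ depending only on $n$ and $P$,
\[
\Big|\sum_{\lambda\in\mathbb F_\ell^\times}\prod_{i=1}^kP\big(K_\ell(\lambda^2x_i)\big)^\circ\Big|\leq C^k\sqrt\ell.
\]
\end{lemma}
\begin{proof}
Let $\mathcal K$ be the Kloosterman sheaf of rank $n$, normalized to have weight $0$. It is lisse on $\mathbb G_m$, tame at $0$, and has slopes $1/n$ at $\infty$. Its geometric and arithmetic monodromy groups are both $G$ \cite[Theorem 4.1.1 and Chapter 11]{Katz88}. With $c_i=a^{n-1}bx_i^{-n}$, the number $(-1)^{n-1}K_\ell(\lambda^2x_i)$ is the trace of Frobenius on $[\times c_i]^*\mathcal K$ at $\lambda^{-2n}$.

Since $c_1\neq\pm c_i$ for $i\geq2$, the Goursat--Kolchin--Ribet criterion \cite[\S\S2--3]{FKM15} shows that the geometric monodromy group of $\bigoplus_i[\times c_i]^*\mathcal K$ contains $G\times1\times\cdots\times1$. As $G$ is connected, this persists after pulling back by $\lambda\mapsto\lambda^{-2n}$.

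Expand each factor in irreducible characters of $G$. The trivial character is absent from the first factor. We obtain $O(1)^k$ trace functions, with coefficients of size $O(1)^k$. Each comes from a lisse sheaf on $\mathbb G_m$ of weight $0$ and rank $O(1)^k$, with no geometric coinvariants, tame at $\infty$ and with slopes at most $2$ at $0$. By the Euler--Poincar\'e formula, $\dim H^1_c$ is at most twice the rank. Deligne's theorem \cite{Deligne80} finishes the proof.
\end{proof}

The case $k=1$ recovers Katz's theorem that $K_\ell(x)$, $x\in\mathbb F_\ell^\times$, becomes equidistributed for $\mu_n$ as $\ell\to\infty$. In particular,
\begin{equation}\label{eq:kappa}
\kappa(p)\to\frac8{3\pi}=0.848\ldots\qquad(n=2).
\end{equation}

\subsection{Definitions and some preparatory lemmas}
A \emph{system} $V$ consists of bounded functions $V_p$ on $\mathbb Z/p\mathbb Z$ with $V_p(0)=0$. We put
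\[
V_m(x)\coloneqq\prod_{p\mid m}V_p(xm/p),\qquad V(m)\coloneqq V_m(1).
\]
Then $V_m(x)=0$ unless $m$ is square-free and coprime to $x$, and $V_{qr}(x)=V_q(xr)V_r(xq)$ for all $q,r$. We use two ranges of primes,
\[
\cP_1\coloneqq\{p:\cL^{1/400}<\log p\leq\cL^{1/200}\},\qquad
\cP_2\coloneqq\{p:\cL^{1/40}<\log p\leq\cL^{1/20}\}.
\]

\begin{definition}
Let $0<\theta<\eta<1/10$ and $j\geq1$. An integer is \emph{rich}, with parameters $\eta,\theta,j$, if it has a square-free divisor $gvwh$ such that $g$ is a product of $j$ primes of $\cP_1$, no prime of $\cP_2$ divides $vw$, and
\[
h\geq X^\theta\text{ is prime},\qquad h^3\leq v\leq w\leq2v\leq X^\eta.
\]
\end{definition}

Let $\mathcal A$ be a random set containing each prime $p$ independently with probability $1/p$.

\begin{lemma}\label{lm:rich}
For all $\eps,\eta\in(0,1/10)$ there is $\theta$ such that, for every fixed $j$, the product of the primes up to $X^\eta$ in $\mathcal A$ is rich with probability $1-O(\eps)$. The implied constant is absolute.
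\end{lemma}
\begin{proof}
We follow the method of \cite{MT84}. With probability $1-O(\eps)$, the set $\mathcal A$ contains $j$ primes of $\cP_1$ and a prime $h\in(X^\theta,X^{\theta/\eps}]$. Let $\mathcal B$ consist of the $p\in\mathcal A$ outside this interval with $\log p>\cL^{1/20}$. Below, the constants in $\ll$ may depend on $\eps$ but not on $\theta$.

For $3\theta\cL/\eps\leq y\leq\cL$, put $\mathcal B_y=\mathcal B\cap[1,e^y]$. Let $\Sigma_y$ be the set of sums $\sum_{p\in\mathcal B_y}s_p\log p$ with $s_p\in\{0,\pm1\}$. Call $y$ \emph{good} if $\Sigma_y\subseteq[-Cy,Cy]$ and $\Sigma_y$ meets at least $y/C$ of the intervals $[k,k+1)$, $k\in\mathbb Z$. We claim that, for a suitable $C=C(\eps)$, each $y$ is good with probability at least $1-\eps$.

The inclusion follows from Markov's inequality. For the other condition, choose all $s_p,s_p'$ independently and uniformly. Put
\[
S(z)=\sum_{p\in\mathcal B,\ p<z}(s_p-s_p')\log p.
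\]
Let $\varrho$ be the probability, given $\mathcal A$, that the two resulting elements of $\Sigma_y$ differ by at most $1$. By Cauchy--Schwarz, $\Sigma_y$ meets at least $1/\varrho$ intervals.

Apply Chernoff's inequality at $x=ye^{-k}$, $k\geq1$, and take a union bound. With probability at least $1-\eps/3$ we get
\[
|\mathcal B\cap(e^x,e^y]|\geq0.97\log(y/x)-C_1(\eps)\qquad(\cL^{1/20}\leq x\leq y).
\]
Put $\gamma=0.97\log3>20/19$. On this event $3^{-|\mathcal B_y|}=o(1/y)$. Splitting according to the largest $p$ with $s_p\neq s_p'$, we obtain
\[
\varrho\ll\frac1y+\sum_{c=\pm1,\pm2}\ \sum_{p\in\mathcal B_y}\Big(\frac{\log p}y\Big)^\gamma\,
\mathbb P\big(|c\log p+S(p)|\leq1\bigm|\mathcal A\big).
\]
We bound the expectation of the double sum. If $\log p\sim x$, then with probability $\gg1$, independently of $S(p)$, the set $\mathcal A$ misses $[p,e^{2x})$. Hence
\[
\mathbb P(|c\log p+S(p)|\leq1)\ll\mathbb P(|c\log p+S(e^{2x})|\leq1).
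\]
For any real $S$, the primes with $\log p\sim x$ and $|c\log p+S|\leq1$ have reciprocal sum $\ll1/x$. So the expectation is $\ll\sum_{x\text{ dyadic},\,x\leq y}(x/y)^\gamma/x\ll1/y$. Markov's inequality proves the claim.

Now condition on $\mathcal A\cap[1,e^y]$, and suppose $y$ is good. With probability $\gg1$, the least $p>e^y$ in $\mathcal A$ is at most $e^{2y}$. The symmetric set $\Sigma_y$ contains $\gg y$ nonnegative points $\sigma$ at mutual distances at least $1$. The intervals $(pe^\sigma,2pe^\sigma]$ are disjoint, and the primes in them have reciprocal sum $\gg1$. So with probability $\gg1$, one of them contains some $p'\in\mathcal A$. Writing $\sigma=\sum s_{p''}\log p''$, put
\[
v=p\prod_{s_{p''}=1}p'',\qquad w=p'\prod_{s_{p''}=-1}p''.
\]
Then $X^{3\theta/\eps}\leq v\leq w\leq2v\leq e^{(C+3)y}$, and only primes up to $e^{(C+3)y}$ have been examined.

Make this attempt successively at $y_i=3(C+3)^i\theta\cL/\eps$ for $0\leq i<I$. With probability at least $1-2\eps$, at least half of the $y_i$ are good. The probability that the first $\lceil I/2\rceil$ attempts at good scales all take place and fail is at most $(1-c')^{I/2}$, where $c'=c'(\eps)>0$. Choose $I$ so that this is at most $\eps$, and then $\theta$ so that $y_I\leq\eta\cL$.
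\end{proof}

Richness depends only on the prime divisors up to $X^\eta$. So the fundamental lemma of the Kubilius model \cite[Chapter III.6]{Tenenbaum15} gives, if $\eta$ is small in terms of $\eps$ and $\delta$,
\begin{equation}\label{eq:rich}
|\{q\leq Q:q\text{ is not rich}\}|\ll\eps Q\qquad(Q\geq X^{\delta}).
\end{equation}
We also use the standard bound \cite[Chapter III.3]{Tenenbaum15}
\begin{equation}\label{eq:mult}
\sum_{k\leq y}\mu^2(k)F(k)\ll\frac y{\log y}\exp\Big(\sum_{p\leq y}\frac{F(p)}p\Big)
\end{equation}
for multiplicative $F$ with $0\leq F(p)\leq4$.

For the next lemma, let $E$ be a finite set with maps $x,y,z$ to finite sets $\mathcal X,\mathcal Y,\mathcal Z$, and a \emph{label} map $N:E\to\mathbb N$. For $\sigma:E\to\mathbb C$ put
\[
\|\sigma\|\coloneqq\sup_{F_i\text{ bounded}}\Big|\sum_{\ee\in E}\sigma(\ee)F_1(x(\ee))F_2(y(\ee))F_3(z(\ee))\Big|.
\]

\begin{lemma}\label{lm:xor}
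Suppose that the fibres of $N$ have size at most $\Delta_1$, those of $(x,z)$ and $(y,z)$ at most $\Delta_2$, and those of $z$ at most $\Delta_3$. Let $s\geq1$. Let $\sigma$ be a random bounded function on $E$ such that $|\EE\prod_{i=1}^{4s}\sigma(\ee_i)^\circ|\leq\eps$ whenever some label occurs exactly once among the $N(\ee_i)$. Then, for $S=|\mathcal X||\mathcal Y|$ and any $d\geq\Delta_1\Delta_2$,
\[
\EE\|\sigma\|^2\ll_s|\mathcal Z|\Big\{\Delta_1|E|+(\Delta_3|E|+dS)\Big(S\eps+S\Big(\frac{\Delta_1\Delta_2}d\Big)^s\Big)^{1/(2s)}\Big\}.
\]
\end{lemma}
\begin{proof}
Cauchy--Schwarz in $z$ removes $F_3$ and leaves a sum over pairs $(\ee,\ee')$ with $z(\ee)=z(\ee')$. At most $\Delta_1|E|$ pairs have equal labels. Regard each other pair as an arrow in $\mathcal X\times\mathcal Y$ from $(x(\ee),y(\ee'))$ to $(x(\ee'),y(\ee))$, with weight $\sigma(\ee)\overline{\sigma(\ee')}$. The weighted adjacency matrix $\mathsf M$ is Hermitian. These pairs contribute the value of its quadratic form at a bounded vector, built from $F_1(x)\overline{F_2(y)}$.

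Let $\Gamma$ be the diagonal matrix whose entry at a point is $d$ plus the number of arrows leaving it. Then $\tr\Gamma\leq\Delta_3|E|+dS$, and
\[
\|\sigma\|^2\leq|\mathcal Z|\big(\Delta_1|E|+\|\Gamma^{-1/2}\mathsf M\Gamma^{-1/2}\|_{\rm op}\tr\Gamma\big).
\]
The $2s$-th power of the operator norm is at most $\tr(\Gamma^{-1}\mathsf M)^{2s}$. This is a sum over closed walks of length $2s$, where a step from a point $\xi$ has mass $\Gamma_{\xi\xi}^{-1}$. All steps from $\xi$ together have mass at most $1$. Hence the walks in which some label occurs exactly once contribute at most $S\eps$ in expectation.

Any other walk has at most $2s$ distinct labels. So at least $s$ of its steps involve a label seen in an earlier step. For such a step there are at most $8s\Delta_1$ choices for the member of $(\ee,\ee')$ carrying that label. The other member then has prescribed $(x,z)$ or $(y,z)$. Thus these steps from a given point have total mass at most $8s\Delta_1\Delta_2/d$, and such walks contribute $\ll_sS(\Delta_1\Delta_2/d)^s$. Jensen's inequality completes the proof.
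\end{proof}

\section{Proof of Theorems \ref{thm:sign} and \ref{thm:bilinear}}\label{sec:sign}

Let $P$ be centred. A \emph{family of type $P$} is a collection of systems $V^\ell$, one for each $\ell\in\cP_2$, such that $V^\ell_\ell(x)=P(K_\ell(x))$ for $\ell\nmid x$. The functions $V^\ell_p$ with $p\neq\ell$ are arbitrary. All our theorems come from the following estimate.

\begin{proposition}\label{pr:main}
Fix a centred $P$ and numbers $0<\theta<\eta<1/10$ and $A>0$. Fix $j$ large in terms of $\theta$ and $A$. Then, uniformly over families of type $P$ and bounded $\beta_r$,
\[
\sum_{\ell\in\cP_2}\ \sum_{\substack{q\leq\sqrt X,\ \ell\mid q\\q\text{ rich}}}\Big|\sum_{\substack{r\leq X/q\\P^+(r)\leq X^{1/2-2\eta}}}\beta_rV^\ell(qr)\Big|\ll X\cL^{-A}.
\]
\end{proposition}

Granting this, fix $\eps>0$ and put $W_p=(\sgn K_p)^\nu$ and $c_0=\int(\sgn z)^\nu d\mu_n$. Then $|c_0|<1$: for even $n$ we have $c_0=0$, and for odd $n$ the support of $\mu_n$ has interior points. Choose $C\geq3$ with $C^{|c_0|-1}\leq\eps$. Let $\cP\subseteq\cP_2$ be the set of primes with $\cL^{1/40}<\log p\leq C\cL^{1/40}$. Choose a constant $C'$ and a centred $P$ such that
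\[
\psi(z)\coloneqq|(\sgn z)^\nu-c_0-C'P(z)|\quad\text{satisfies}\quad\int\psi\,d\mu_n\leq\frac\eps{\log C}.
\]
The function $\psi$ is continuous away from the $\mu_n$-null set $\{0\}$. So the mean of $\psi(K_\ell(x))$ over $x\bmod\ell$ is $O(\eps/\log C)$ for $\ell\in\cP$.

Define a family of type $P$ as follows. For $p\in\cP$ with $p<\ell$, let $V^\ell_p$ equal $c_0$ on nonzero classes. For all other $p\neq\ell$, let $V^\ell_p=W_p$. Replace the factors $W_\ell$, $\ell\in\cP$, by $c_0$ one at a time, in increasing order. This gives
\begin{equation}\label{eq:telescope}
\Big|W(m)-C'\sum_{\ell\in\cP,\ \ell\mid m}V^\ell(m)\Big|\leq\mathcal E(m)\coloneqq\mu^2(m)\prod_{\ell\in\cP,\ \ell\mid m}|c_0|+\sum_{\ell\in\cP,\ \ell\mid m}\psi(K_\ell(m/\ell)).
\end{equation}
By \eqref{eq:mult} and periodicity, the mean of $\mathcal E(m)$ over $m\leq X$ is $O(\eps)$. So is the mean of $\mathcal E(qr)$ over $q\leq Q$, $r\leq R$, when $X=QR$ and $R^\delta\leq Q\leq R$.

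Take $\eta\leq\eps$ small enough for \eqref{eq:rich}, with $\delta/2$ in place of $\delta$; for Theorem~\ref{thm:sign} we may take $\delta=1$. Then take $\theta$ from Lemma~\ref{lm:rich}, and $j$ from Proposition~\ref{pr:main} with $A=1$.

\begin{proof}[Proof of Theorem \ref{thm:sign}]
At a cost of $O(\eps X)$, replace the condition $P^+(m)\leq\sqrt m$ by $P^+(m)\leq X^{1/2-2\eta}$. Write $m=qr$, where $q$ is composed of the prime factors up to $X^\eta$. The mean of $\log q$ is $O(\eta\cL)$. With \eqref{eq:rich}, this shows that $q$ is rich and $q\leq\sqrt X$ for all but $O(\eps X)$ values of $m$. For the remaining $m$, use $f(m)=f(q)f(r)$, then \eqref{eq:telescope}, then Proposition~\ref{pr:main}. The sum is therefore $O(\eps X)$. The last assertion follows from Weyl's criterion with $f=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bilinear}]
Put $X=QR$, so that $Q\leq\sqrt X$. Discard the $O(\eps Q)$ values of $q$ that are not rich, and the $O(\eps R)$ values of $r$ with a prime factor in $(X^{1/2-2\eta},X^{1/2}]$. By \eqref{eq:telescope} and Proposition~\ref{pr:main}, what remains is $O(\eps X)$.
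\end{proof}

\section{Proof of Proposition \ref{pr:main}}\label{sec:main}

Let $B$ be a power of $2$. Choose $\ell\in\cP_2$ and $p_1,\dots,p_j\in\cP_1$ with probabilities proportional to their reciprocals. Choose integers $v,w\in[B,4B)$ uniformly. All choices are independent. Put $g=p_1\cdots p_j$. We write $u$ both for the product $\ell gvw$ and for the tuple of choices.

\begin{lemma}\label{lm:bias}
Fix $P,\theta$, $k\geq2$ and $j>20$. For $1\leq\alpha\leq k$, let $N_\alpha=h_\alpha r_\alpha\leq X^2$ be positive integers, where $h_\alpha$ is a prime in $[X^\theta,(2B)^{1/3}]$. Suppose $N_1\neq N_\alpha$ for $\alpha\geq2$. Then for every family of type $P$,
\[
\Big|\EE_u\prod_{\alpha=1}^kV^\ell_{uh_\alpha}(r_\alpha)^\circ\Big|\leq\cL^{-j/500}.
\]
\end{lemma}

We deduce the proposition first and prove the lemma afterwards.

\begin{proof}[Proof of Proposition \ref{pr:main}]
Every $q$ in the sum can be written as $uhq_0$, with $u=\ell gvw$ and $g,v,w,h$ as in the definition of richness. We sum over all such representations, and replace the absolute values by bounded coefficients $c(u,h,q_0)$. Split into dyadic ranges
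\[
u\sim U,\quad v\sim B,\quad h\sim H,\quad q_0\sim Q_0,\quad r\sim R,
\]
and put $M=Q_0R$. We have $H\geq X^\theta/2$ and $UH\leq X^{3\eta}$. By the divisor bound we may assume $X^{1-\theta/100}\leq UHM\leq X$. At the cost of a factor $O(\cL)$ and a change of the bounded coefficients, we remove the condition $qr\leq X$ \cite[Lemma 13.11]{IK04}.

\emph{Step 1: three factors.} Put $Z=M^{1/2}H^{-1/8}$. The bounds above give
\[
q_0\leq\sqrt X/(UH)\leq Z,\qquad P^+(r)\leq M^{1/2}.
\]
Multiply $q_0$ by the prime factors of $r$ in increasing order, and let $m_3$ be the last product not exceeding $Z$. Let $m_1$ be the next prime and $m_2$ the product of the remaining ones. Then $q_0r=m_1m_2m_3$, with $m_1\leq M^{1/2}$ and $m_2\leq4M^{1/2}H^{1/8}$. After a further splitting $m_i\sim M_i$, we have
\begin{equation}\label{eq:sizes}
M_1\ll M_2M_3,\qquad M_2\ll H^{1/4}M_1M_3,\qquad M_3\ll H^{-1/4}M_1M_2.
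\end{equation}
There are $O(\cL^8)$ choices of ranges. Fix one.

\emph{Step 2: the hypergraph.} Let $E$ be the set of triples $\ee=(h,q_0,r)$ that occur and have $hq_0r$ square-free. The others contribute zero. Put $N(\ee)=hq_0r$ and
\begin{gather*}
x(\ee)=(m_1,\ hm_2m_3\bmod m_1),\qquad y(\ee)=(m_2,\ hm_1m_3\bmod m_2),\\
z(\ee)=(h,\ q_0,\ m_3,\ m_1m_2\bmod m_3).
\end{gather*}
The pair $(y,z)$ determines $h,q_0,m_2,m_3$ and the class of $m_1$ modulo $m_2m_3$. The pair $(x,z)$ behaves symmetrically. Since $q_0\mid m_3$, the divisor bound and \eqref{eq:sizes} give, in the notation of Lemma~\ref{lm:xor},
\begin{equation}\label{eq:params}
\begin{gathered}
|E|\ll HM,\qquad S\ll M_1^2M_2^2\ll X^2,\qquad|\mathcal Z|\leq X^{o(1)}HM_3^2,\\
\Delta_1=X^{o(1)},\qquad\Delta_2\ll H^{1/4},\qquad\Delta_3\leq X^{o(1)}M_1M_2/M_3.
\end{gathered}
\end{equation}

Each tuple $u$ that occurs has probability $\gg1/(U\cL)$. We absorb into $c(u,h,q_0)$ the ratio of the counting measure to this probability, divided by a constant multiple of $U\cL$, together with all conditions on $u$. Then our sum is
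\begin{equation}\label{eq:box}
\ll U\cL\sum_{\ee\in E}|\EE_u\Phi_u(\ee)|,\qquad\Phi_u(\ee)\coloneqq c(u,h,q_0)V^\ell(uhm_1m_2m_3).
\end{equation}
By twisted multiplicativity,
\[
\Phi_u(\ee)=\sigma_u(\ee)F_{1,u}(x(\ee))F_{2,u}(y(\ee))F_{3,u}(z(\ee)),\qquad\sigma_u(\ee)\coloneqq V^\ell_{uh}(q_0r),
\]
with bounded functions $F_{i,u}$.

\emph{Step 3: tensor powers.} Put $s=\lceil8/\theta\rceil$ and $J=\lceil1000\cL/(j\log\cL)\rceil$. Take $2J$ independent copies $u_i,u_i'$ of $u$, and let $\sigma=\prod_{i\leq J}\sigma_{u_i}\overline{\sigma_{u_i'}}$. Products of bounded functions are bounded, so
\[
\sum_{\ee\in E}|\EE_u\Phi_u(\ee)|^{2J}\leq\EE\|\sigma\|.
\]
If some label occurs exactly once among $\ee_1,\dots,\ee_{4s}$, Lemma~\ref{lm:bias} gives
\[
\Big|\EE\prod_i\sigma(\ee_i)^\circ\Big|=\Big|\EE_u\prod_i\sigma_u(\ee_i)^\circ\Big|^{2J}\leq\cL^{-jJ/250}\leq X^{-4}.
\]
Apply Lemma~\ref{lm:xor} with $d=H$. Since $(\Delta_1\Delta_2/d)^s\leq H^{-s/2}\ll X^{-4}$, we find from \eqref{eq:params} that
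\[
\EE\|\sigma\|^2\leq X^{o(1)}(HM)^2\big(H^{-1/4}+X^{-1/s}\big).
\]
Hence $\EE\|\sigma\|\leq HMX^{-1/(3s)}$. By H\"older's inequality,
\[
\sum_{\ee\in E}|\EE_u\Phi_u(\ee)|\ll HMX^{-1/(6sJ)}\ll HM\cL^{-j/(7000s)}.
\]
With \eqref{eq:box}, the whole sum is $\ll X\cL^{10-j/(7000s)}$. Since $s$ does not depend on $j$, the proposition follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:bias}]
\emph{Step 1: a small set of values of $g$.} Put $I=\lfloor\cL^{1/200}\rfloor$. We may generate each $p_i$ by sampling $I$ independent candidates and then picking one uniformly. Let $\Pi$ be the product of all $jI$ candidates, so $\log\Pi\leq j\cL^{1/100}$. Let $\mathcal G$ be the set of possible values of $g$.

A given prime is sampled with probability at most $\exp(-\cL^{1/400})$. So, outside an event of probability $\cL^{O(1)}\exp(-\cL^{1/400})$, the following statements hold.
\begin{enumerate}
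\item The number $\Pi$ is square-free and coprime to $N_1\cdots N_k$. In particular $D\coloneqq|\mathcal G|=I^j$.
\item We have $\ell\nmid N_1\cdots N_k$. Also $\ell\nmid(N_\alpha g)^{2n}-(N_1g')^{2n}$ whenever $g,g'\in\mathcal G$ and $(\alpha,g)\neq(1,g')$.
\end{enumerate}
The differences in (2) are nonzero by (1) and the hypothesis on $N_1$, and together they have $\cL^{O(1)}$ prime factors. Fix candidates and $\ell$ satisfying (1) and (2). The event $(vw,\Pi)>1$ is equally negligible, and pairs with $(v,w)>1$ contribute zero.

\emph{Step 2: the graph.} Define a system by $\widetilde V_p(x)=\prod_\alpha V^\ell_p(N_\alpha x)^\circ$. The product in the lemma equals $\tau(g,v,w)\widetilde V_v(\ell gw)\widetilde V_w(\ell gv)$, where
\[
\tau(g,v,w)\coloneqq\widetilde V_\ell(gvw)\,\widetilde V_g(\ell vw)\prod_\alpha V^\ell_{h_\alpha}(\ell gvwr_\alpha)^\circ.
\]
Take as vertices the pairs $(v,x)$ with $v\in[B,4B)$, $(v,\Pi)=1$ and $x\in(\mathbb Z/v\mathbb Z)^\times$. There are at most $\mathcal V\coloneqq16B^2$ of them. For each $g\in\mathcal G$ and each coprime pair $v,w$ of such integers, draw an arrow
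\[
(v,gw\bmod v)\longrightarrow(w,gv\bmod w)
\]
with weight $\tau(g,v,w)$ and label $gvw$. At most $3D$ arrows leave a vertex, and they have distinct labels. The weighted adjacency matrix $\mathsf A$ is symmetric. We must bound $\Sigma/(9B^2D)$, where $\Sigma=\phi^{\mathsf T}\mathsf A\phi$ and $\phi(v,x)=\widetilde V_v(\ell x)$.

Attach to $(v,x)$ the point $\xi=\overline x/v\in\mathbb R/\mathbb Z$. Distinct vertices give points at least $1/(16B^2)$ apart. For pairwise coprime $g,v,w$ we have
\[
\frac{\overline{gw}}v+\frac{\overline{gv}}w+\frac{\overline{vw}}g\equiv\frac1{gvw}\pmod1.
\]
So a walk of length $2t$ from $\xi$ ends within $2t/B^2$ of $\xi+\Pi^{-1}\mathbb Z$. Therefore, with $\mathsf S=\mathsf A^*\mathsf A$, each row of $\mathsf S^t$ has at most $65t\Pi$ nonzero entries.

Put $t=\lceil\cL^{1/100}\rceil$ and $T=4t$. By the Cauchy--Schwarz and Jensen inequalities,
\[
|\Sigma|^{2t}\leq\mathcal V^{2t-1}\langle\mathsf S^t\phi,\phi\rangle\leq\mathcal V^{2t-1}\big(65t\Pi\mathcal V\tr\mathsf S^{2t}\big)^{1/2}.
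\]
We shall prove that
\begin{equation}\label{eq:trace}
\tr\mathsf S^{2t}\ll\mathcal V(4T\sqrt D)^T.
\end{equation}
Since $(65t\Pi)^{1/T}\ll1$, this gives $|\Sigma|/(B^2D)\ll T/\sqrt D\ll\cL^{1/100-j/400}$, which suffices for $j>20$.

\emph{Step 3: closed walks.} The trace is a sum of $\prod_i\tau(g_i,v_i,v_{i+1})^\circ$ over closed walks, with indices $i$ taken modulo $T$. The condition for consecutive arrows to meet is
\begin{equation}\label{eq:rec}
g_iv_{i+1}=g_{i-1}v_{i-1}+k_iv_i
\end{equation}
for integers $k_i$, and necessarily $|k_i|\leq4\Pi$. Call $(g_i,k_i)_{i\bmod T}$ the \emph{type} of the walk. There are $\exp(O(\cL^{1/50}))$ types. We consider only those that occur.

For a given type, \eqref{eq:rec} expresses $v_i$, $0\leq i\leq T+1$, as a linear form $L_i$ in $\mathbf v=(v_0,v_1)$. The form $\Pi^TL_i$ has integer coefficients of size $\exp(O(\cL^{1/50}))$. Moreover $\det(L_i,L_{i+1})=\pm g_0/g_i$ is a unit of $\mathbb Z[1/\Pi]$. Unless $(L_T,L_{T+1})=(L_0,L_1)$, the type has only $O(B)$ closed walks, and all such types contribute $o(B^2)$. For the other types, consider the quadratic forms $f_i=g_iL_iL_{i+1}$, $0\leq i<T$.

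If each $f_i$ equals another of these forms, then every label on the walk is repeated. Such a walk has at most $T/2$ steps with a new label, and each other step can be chosen in at most $T$ ways. So there are at most $\mathcal V\,2^T(3D)^{T/2}T^T$ such walks in all, which is acceptable for \eqref{eq:trace}.

It remains to show that a type in which some $f_{i_0}$ differs from all the other $f_i$ contributes
\begin{equation}\label{eq:type}
\ll B^2\exp(-\cL^{1/45}).
\end{equation}

\emph{Step 4: removing the periodic factors.} The walks of this type correspond to the $\mathbf v\in\mathbb Z^2$ satisfying three conditions:
\begin{itemize}
\item $\mathbf v$ lies in the convex set $\Omega=\{B\leq L_i<4B\text{ for all }i\}$;
\item each $L_i(\mathbf v)$ is an integer coprime to $\Pi$, which is a condition modulo $\Pi^{T+1}$;
\item $(v_0,v_1)=1$.
\end{itemize}
Indeed, \eqref{eq:rec} then forces $(v_i,v_{i+1})=1$ for all $i$. Detect the last condition by $\sum_{d\mid(v_0,v_1)}\mu(d)$. The terms with $d>\exp(\cL^{1/45})$ satisfy \eqref{eq:type}. Each smaller $d$ gives a sum
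\begin{equation}\label{eq:periodic}
\sum_{\mathbf v\in\Omega\cap\mathbb Z^2}\Theta(\mathbf v)\prod_{\alpha=1}^k\Psi_\alpha(\mathbf v),\qquad
\Theta(\mathbf v)\coloneqq\prod_{i,\alpha}V^\ell_\ell(N_\alpha f_i(\mathbf v))^\circ.
\end{equation}
Here $\Theta$ is a function on $\mathbb F_\ell^2$. Each $\Psi_\alpha$ is bounded and periodic modulo $h_\alpha'=h_\alpha d\Pi^{T+1}$, a number coprime to $\ell$.

We use a form of the $q$-analogue of van der Corput's method. Shift $\mathbf v$ by $\sum_\alpha h'_\alpha\mathbf y_\alpha$, where each $\mathbf y_\alpha\in\{1,\dots,\ell\}^2$. The shifts have length at most $B^{1/2}$, so the sum changes by $O(B^{3/2})$. Average over the $\mathbf y_\alpha$. The factor $\Psi_\alpha$ does not depend on $\mathbf y_\alpha$, so $k$ applications of Cauchy--Schwarz remove all these factors. Since $h_\alpha'\mathbf y_\alpha$ is uniform on $\mathbb F_\ell^2$, the sum \eqref{eq:periodic} is $\ll B^2\mathcal U^{2^{-k}}+B^{3/2}$, where
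\[
\mathcal U\coloneqq\mathop{\EE}_{\mathbf v,\mathbf y_1,\dots,\mathbf y_k\in\mathbb F_\ell^2}\ \prod_{\omega\in\{0,1\}^k}\Theta(\mathbf v+\omega\cdot\mathbf y)^\circ
\]
is the $2^k$-th power of the Gowers norm of $\Theta$.

\emph{Step 5: cancellation modulo $\ell$.} The product in $\mathcal U$ consists of $O(T)$ values of $V^\ell_\ell$, at the arguments
\[
x_{\alpha,i,\omega}=N_\alpha f_i(\mathbf v+\omega\cdot\mathbf y).
\]
We claim that $x_{\alpha,i,\omega}^{2n}-x_{1,i_0,0}^{2n}$ is a nonzero polynomial over $\mathbb F_\ell$ unless $(\alpha,i,\omega)=(1,i_0,0)$.

For $\omega\neq0$ this is clear, since only the first term involves $\mathbf y$. Suppose $\omega=0$ and the polynomial vanishes. Then $L_i,L_{i+1}$ are proportional modulo $\ell$ to $L_{i_0},L_{i_0+1}$, in some order. As $\log\ell>\cL^{1/40}$, the bound on the coefficients shows that they are proportional over $\mathbb Q$. The ratios are units of $\mathbb Z[1/\Pi]$, because the forms are primitive over that ring. On an actual walk the forms take positive integer values coprime to $\Pi$, so the ratios are $1$. Thus $L_iL_{i+1}=L_{i_0}L_{i_0+1}$. Now (2) gives $\alpha=1$ and $g_i=g_{i_0}$. Hence $f_i=f_{i_0}$, and so $i=i_0$. This proves the claim.

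It follows that none of these polynomials vanishes at $(\mathbf v,\mathbf y)$, outside a set of density $O(T/\ell)$. Scaling $(\mathbf v,\mathbf y)$ by $\lambda\in\mathbb F_\ell^\times$ multiplies every argument by $\lambda^2$. If some argument is zero, the product vanishes. Otherwise we average over $\lambda$ by Lemma~\ref{lm:products}. This gives
\[
\mathcal U\ll T/\ell+e^{O(T)}\ell^{-1/2}\ll\ell^{-1/3}.
\]
So \eqref{eq:periodic} is $\ll B^2\exp(-c\cL^{1/40})$ for some $c=c(k)>0$. Summing over $d\leq\exp(\cL^{1/45})$ proves \eqref{eq:type}.
\end{proof}

\section{Proof of Theorem \ref{thm:primes}}\label{sec:primes}

From now on $n=2$ and $a=b=1$. Call $q$ \emph{admissible} if it is square-free and rich and has a prime factor in $\cP_2$. Since $\sum_{\ell\in\cP_2}1/\ell\to\infty$, the last condition holds for almost all $q$.

Fix $A,C\geq1$, and let $|\beta_r|\leq C^{\omega(r)}$. If $j$ is large in terms of $\theta,A,C$, then
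\begin{equation}\label{eq:II}
\sum_{\substack{q\leq\sqrt X\\q\text{ admissible}}}C^{\omega(q)}\Big|\sum_{\substack{r\leq X/q\\P^+(r)\leq X^{1/2-2\eta}}}\beta_rK(qr)\Big|\ll X\cL^{-A}.
\end{equation}
Indeed, $K(qr)=2^{\omega(q)+\omega(r)}V(qr)$ for the system $V_p=K_p/2$. The terms in which $(2C)^{\omega(q)}$ or $(2C)^{\omega(r)}$ exceeds a sufficiently large power of $\cL$ are negligible, by the usual moment bounds for the divisor function. To the others we apply Proposition~\ref{pr:main} with $P(z)=z/2$.

The spectral input is the following estimate of Fouvry and Michel \cite{FM07}, in the square-free form of \cite[Lemma 9]{Xi15}. For a fixed smooth $G$ supported in $[1/2,1]$, and fixed $\eta,A>0$,
\begin{equation}\label{eq:I}
\sum_{d\leq2X^{1/2-\eta}}3^{\omega(d)}\Big|\sum_{d\mid m}G(m/X)K(m)\Big|\ll X\cL^{-A}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:primes}]
For square-free $q$ and an interval $\mathcal I$ of length at least $2q$, the Brun--Titchmarsh inequality gives, for any integer $c$,
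\begin{equation}\label{eq:BT}
\sum_{p\in\mathcal I}|K_q(cp)|\ll\frac{\kappa(q)|\mathcal I|}{\log(|\mathcal I|/q)}.
\end{equation}
Also $|K(qp)|\leq2|K_q(p)|$. So at a cost of $O(\eps Q\pi(Y))$ we may discard $q\leq\eps Q$, and alter the cutoff $p\leq y$ on two intervals of length $\eps Y$. This turns the cutoff into $G_0(qp/(QY))$, where $G_0$ belongs to a finite list, depending only on $\eps$, of smooth functions compactly supported in $(0,\infty)$. After a partition of unity and a change of $\delta$, it suffices to prove
\begin{equation}\label{eq:smooth}
\sum_{q\sim Q}\frac{\mu^2(q)}{\kappa(q)}\Big|\sum_pG(qp/X)K(qp)\Big|=o(X/\cL)\qquad(X^\delta\leq Q\leq X^{1/2-\delta})
\end{equation}
for each fixed smooth $G$ supported in $[1/2,1]$. Implied constants may now depend on $G$ and $\delta$.

Fix $\eps>0$. Choose $\eta_0>0$ such that $P^+(q)\geq X^{\eta_0}$ for all but $\eps Q$ integers $q\sim Q$. Take $\eta$ small in terms of $\eps,\delta,\eta_0$. Then take $\theta$ from Lemma~\ref{lm:rich}, and take $j$ large. By \eqref{eq:rich} and \eqref{eq:BT}, at a cost of $O(\eps X/\cL)$ we may restrict to admissible $q$ with $P^+(q)\geq X^{\eta_0}$.

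Fix a smooth $\chi:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
z=X^\eta,\qquad D=X^{1/2-2\eta}/Q\geq X^{\delta/2},\qquad
\lambda(r)=\sum_{d\mid r}\mu(d)\chi\Big(\frac{\log(d/D)}{\log z}\Big).
\]
By \eqref{eq:kappa}, $\sum_{q\mid d}1/\kappa(q)\ll3^{\omega(d)}$ for square-free $d$. So \eqref{eq:I} gives
\[
\sum_{q\sim Q}\frac{\mu^2(q)}{\kappa(q)}\Big|\sum_r\lambda(r)G(qr/X)K(qr)\Big|=o(X/\cL).
\]
For admissible $q$, the terms with $P^+(r)\leq X^{1/2-2\eta}$ contribute $o(X/\cL)$ in total. This follows from \eqref{eq:II} and Mellin inversion.

Every other $r$ has the form $kp$, with $p>X^{1/2-2\eta}$ and $k\leq Dz^4$. Since $p>Dz$, we have $\lambda(r)=\lambda(k)$. This equals $1$ for $k=1$, which gives the sum in \eqref{eq:smooth}. It equals $0$ for $1<k\leq D$.

Suppose $D<k\leq Dz^4$ and $qk$ is square-free. Put $p_0=P^+(q)$ and $q'=qk/p_0$. Then $|K(qkp)|\leq4|K_{q'}(p_0p)|$ and $X/(qk)\geq q'X^{\eta_0/2}$. By \eqref{eq:BT},
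\[
\sum_{p\leq X/(qk)}|K(qkp)|\ll\frac{\kappa(q)\kappa(k)X}{\eta_0qk\cL}.
\]
By Lemma~\ref{lm:boundary} below, these $k$ contribute $\ll\eta^{1/10}X/(\eta_0\cL)$. This is $O(\eps X/\cL)$ by the choice of $\eta$, and \eqref{eq:smooth} follows.
\end{proof}

\begin{lemma}\label{lm:boundary}
With an implied constant independent of $\eta$,
\[
\sum_{D<k\leq Dz^4}\frac{\mu^2(k)\kappa(k)|\lambda(k)|}k\ll\eta^{1/10}.
\]
\end{lemma}
\begin{proof}
Put $\tau=\log(k/D)/\log z\in(0,4]$. Use $\sum_{d\mid k}\mu(d)=0$ and replace $d$ by $k/d$. This gives
\[
\lambda(k)=-\mu(k)\sum_{d\mid k}\mu(d)\,(1-\chi)\Big(\tau-\frac{\log d}{\log z}\Big).
\]
The function $y\mapsto e^y(1-\chi)(\tau-y)\chi(-y)$ is supported in $[-1,4]$, and its derivatives are $O(1)$ uniformly in $\tau$. Fourier inversion therefore yields
\[
\kappa(k)|\lambda(k)|\ll\int_{\mathbb R}\frac{F_t(k)\,dt}{(1+|t|)^{10}},\qquad
F_t(k)\coloneqq\prod_{p\mid k}\kappa(p)\big|1-p^{-(1+it)/\log z}\big|.
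\]
For $p\leq z$ we have $F_t(p)\leq2\min(2,(1+|t|)\log p/\log z)$. For $p>z$, \eqref{eq:kappa} gives $F_t(p)\leq0.9(1+p^{-1/\log z})$. Hence
\[
\sum_{p\leq X}\frac{F_t(p)}p\leq4\log(1+|t|)+0.9\log(1/\eta)+O(1).
\]
By \eqref{eq:mult}, each of the $O(\eta\cL)$ dyadic ranges of $k$ contributes $O(\eta^{-0.9}/\cL)$.
\end{proof}

\section{Proof of Theorem \ref{thm:mobius}}\label{sec:mobius}

All moduli in this section are square-free. Put $\rho(m)=|K(m)|/\kappa(m)$, and choose $C$ with $2/\kappa(p)\leq C$ for all $p$. Then
\begin{equation}\label{eq:rho}
\rho(dr)\leq C^{\omega(r)}|K_d(r)|/\kappa(d).
\end{equation}
Apply the upper bound sieve in each reduced class modulo $d$. For $d\leq X^{1/10}$ and $k\geq20$ it gives
\begin{equation}\label{eq:sieve}
\sum_{\substack{r\leq X/d\\p\mid r\Rightarrow p>X^{1/k}}}\rho(dr)\ll\frac{kC^kX}{d\cL}.
\end{equation}

Fix $\eps>0$ and a large integer $k_0$. Call $m$ \emph{exceptional} if the product of its prime factors up to $X^{1/k_0}$ exceeds $X^{1/10}$. For such $m$, multiply the prime factors in increasing order, and let $d$ be the last product not exceeding $X^{1/10}$. Then $d>X^{1/20}$, and $X^{1/(k+1)}<P^+(d)\leq X^{1/k}$ for some $k\geq k_0$. Rankin's trick with exponent $20k\log(2C)/\cL$ gives
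\[
\sum_{d>X^{1/20},\ P^+(d)\leq X^{1/k}}\frac{\mu^2(d)}d\ll(2C)^{-k}\cL.
\]
By \eqref{eq:sieve}, the sum of $\rho(m)$ over exceptional $m\leq X$ is $\ll X\sum_{k\geq k_0}k2^{-k}$. Fix $k_0$ so that it is at most $\eps X$.

Write each non-exceptional $m$ as $dr$, where $d\leq X^{1/10}$ is the product of its prime factors up to $X^{1/k_0}$. Let $\delta$ be small in terms of $\eps$ and $k_0$.

Consider first the moduli $m=qp$ with $p=P^+(m)>X^{1/2-\delta}$. Here $q<X^{1/2+\delta}$. The range $X^\delta<q\leq X^{1/2-\delta}$ contributes $o(X)$. To see this, use \eqref{eq:kappa} and \eqref{eq:BT} to replace $1/\kappa(p)$ by $3\pi/8$; then Theorem~\ref{thm:primes} gives $o(X/\cL)$ for each dyadic range of $q$. For each remaining $q$, \eqref{eq:rho} and \eqref{eq:BT} show that the non-exceptional $m$ contribute $\ll_{k_0}X/(q\cL)$. The total over these $q$ is $\ll_{k_0}\delta X$, which we may take to be at most $\eps X$.

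Now consider the non-exceptional $m=dr$ with $P^+(m)\leq X^{1/2-\delta}$. Take $\eta<\min(\delta/2,1/k_0)$. The product of the primes up to $X^{1/k_0}$ in $\mathcal A$ equals $d$ with probability $\gg1/(d\cL)$. So by \eqref{eq:sieve}, the inadmissible $d$ contribute $\ll_{k_0}X$ times the probability that this product is inadmissible. By Lemma~\ref{lm:rich}, a suitable $\theta$ makes this contribution at most $\eps X$, for every fixed $j$. For large $j$, the admissible $d$ contribute $o(X)$ by \eqref{eq:II}.

The whole sum is thus $O(\eps X)$, and the theorem follows. \qed

\end{document}
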